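# Three-dimensional mirror symmetry for quiver varieties of affine type A

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the mirror symmetry conjecture of Aganagic and Okounkov for Nakajima varieties of cyclic quivers, with the standard stability condition and arbitrary dimension vector, framing and equivariant chamber. The elliptic stable envelope transforms the K-theoretic vertex functions of such a variety into those of its level–rank dual. The normalized elliptic stable envelope matrices of the two varieties are inverse to each other. Special cases are the self-duality of $\mathrm{Hilb}^n(\mathbb C^2)$ and mirror symmetry for the instanton moduli spaces $\mathcal M(n,r)$.

## 1. Introduction

Konno and Smirnov [KS] construct vertex operators of an elliptic quantum toroidal algebra from the elliptic stable envelopes of $\mathcal M(n,r)$, and recover the vertex functions of $\mathcal M(n,r)$ from them. The central conjecture about these two objects is 3d mirror symmetry, proposed by Aganagic and Okounkov (see [RSVZ, D, BD]). It predicts that the stable envelope of a variety $X$ carries its vertex functions to those of a dual variety $X^!$, with equivariant and Kähler variables exchanged. For instanton moduli spaces the underlying physical duality goes back to [BHOO].

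The conjecture is known for hypertoric varieties [SZ] and in finite type A. There, after the cases in [RSVZ, D], Botta and Rimányi [BR] proved it for stable envelopes, and Botta and Dinkins [BD] for vertex functions.

In affine type the results have been partial. Koroteev and Zeitlin [KZ] treat quantum K-rings, and Lyu and Rimányi [LR] treat Goresky–MacPherson duality. The closest result is due to Wuebben [W, Theorem 1.2], who proves that the *formal* double series at each fixed point of $\mathrm{Hilb}^n(\mathbb C^2)$ is symmetric. This is the case $m=r=1$ of part (A) of the theorem in §2.6. We prove (A) for all $m,r$, and then both parts (B) and (C) of the conjecture. To my knowledge, (B) and (C) are new even for the Hilbert scheme.

The proof does not use the theorem of [W]. We first treat one fixed point, by evaluating a trace on Macdonald polynomials in two ways (§4). Difference equations carry this identity to fixed points with very long first rows (§§5–6). Letting those rows tend to infinity gives every fixed point of every variety. Sections 7 and 8 deduce (B) and (C).

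## 2. Definitions and the theorem

### 2.1 Notation

Let $q,\hbar$ be algebraically independent complex numbers with $|q|<1$, and put $t=q/\hbar$. Write
$$\varphi(x)=\prod_{i\ge0}(1-q^ix),\qquad (x)_\delta=\varphi(x)/\varphi(q^\delta x),\qquad \theta(x)=\varphi(x)\varphi(q/x).$$
For a sum of monomials $E=\sum n_ww$, put $E^*=\sum n_ww^{-1}$ and
$$\theta(E)=\prod\theta(w)^{n_w},\qquad \Gamma(E)=\prod\Big(\frac{\varphi(tw)}{\varphi(w)}\Big)^{n_w},\qquad \Phi(E)=\Gamma(\hbar E).$$
Define $\Gamma^!,\Phi^!$ by interchanging $\hbar$ and $t$. We have
$$\Phi(wq^\delta-w)=(\hbar w)_\delta/(qw)_\delta. \tag{1}$$
Call $\delta$ the *degree* of $w$. The *flip* $x\mapsto1/(\hbar x)$, applied to both monomials, multiplies (1) by $t^\delta$. For $\Phi^!$ the flip is $x\mapsto1/(tx)$ and the factor is $\hbar^\delta$.

### 2.2 Tables

Fix $m,r\ge1$. A *table* is a function $M:\mathbb Z^2\to\{0,1\}$ with $M(i+m,j-r)=M(i,j)$ such that, for each $j$, it equals $1$ for $i\ll0$ and $0$ for $i\gg0$. Here $i$ labels rows and $j$ labels columns. The transpose is a table with $m$ and $r$ exchanged. This is the usual combinatorics of level–rank duality (compare [U, RS]). Sums and products over cells, or pairs of cells, are taken modulo the period. Put
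$$h_{ij}=\sum_{i'>i}M(i',j),\qquad k_{ij}=\sum_{j'>j}M(i,j').$$

Take variables $y_j$ $(j\in\mathbb Z/r)$ and $z_i$ $(i\in\mathbb Z/m)$. Define $u_j,\zeta_i$ by $u_{j+1}=y_ju_j$, $\zeta_{i+1}=z_i\zeta_i$ and $u_r=\zeta_m=1$. Put
$$a=\prod y_j,\quad a^!=\prod z_i,\quad U_{ij}=u_j\hbar^{h_{ij}+M(i,j)},\quad Z_{ij}=\zeta_it^{k_{ij}+M(i,j)}.$$
An *inversion* is a $0$ together with a later $1$ in the same row or column. Set
$$\mathcal N_M=\sum_{\text{row inversions }j<j'}U_{ij'}/U_{ij},\qquad \mathcal N^!_M=\sum_{\text{column inversions }i<i'}Z_{i'j}/Z_{ij}.$$

Two tables $M,M'$ lie in the same *block* if
$$\eta_{ij}=\sum_{i'>i,\;j'>j}(M'-M)(i',j')$$
has finite support modulo the period. Write $M\preceq M'$ if moreover $\eta\ge0$. Both notions are invariant under transposition.

### 2.3 Varieties

Define the charge $c_j$ by $h_{ij}=c_j-i$ for $i\ll0$. Column $j$ is the boundary path of a partition $\lambda^j$, whose hooks are the inversions of that column. Its diagonal of content $i-c_j$ has $\ell_{ij}=h_{ij}-\max(c_j-i,0)$ boxes. Put $v_i=\sum_{j\in\mathbb Z}\ell_{ij}$ and $W_i=\sum_{j:\,c_j=i}u_j$. Since $\eta_{i,j-1}-\eta_{ij}=h'_{ij}-h_{ij}$, a block is exactly the set of tables with given $c$ and $v$.

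Attach to a block the Nakajima variety $X$ of the cyclic quiver $\mathbb Z/m$ with dimensions $v_i$ and framings $W_i$. The stability condition is that the framing generates. The torus $T=A\times\mathbb C^*_\hbar$ acts, where $A$ has coordinates $y_j$. With tautological bundles $V_{i+m}=a^{-1}V_i$, the polarization and the cotangent bundle are
$$T^{1/2}=\sum_{i\bmod m}(V_iV_{i-1}^*-V_iV_i^*+V_iW_i^*),\qquad T^*=\hbar T^{1/2}+(T^{1/2})^*.$$
The $A$-fixed points are the tables of the block. At $M$,
$$V_i=\sum_jV_{ij},\qquad V_{ij}=u_j\sum_{k=1}^{\ell_{ij}}\hbar^{h_{ij}-k}. \tag{2}$$

We use the chamber $y\to0$. A monomial is *small* or *large* if it tends to $0$ or to $\infty$ there. Let $N_M$ be the small part of $T^*_M$.

Every nonempty variety of a cyclic quiver with nonzero framing occurs. Every chamber with $a\to0$ occurs too, since we may reorder the framing characters and multiply them by powers of $a$. Reversing the quiver gives the chambers with $a\to\infty$.

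The *mirror* $X^!$ is the variety of the transposed block, with $y\leftrightarrow z$ and $\hbar\leftrightarrow t$. We label its fixed points by the same tables.

We will also view $X$ as a component of the $\mathbb Z/m$-fixed locus in $\mathcal M(\sum v_i,r)$. Put $t_1^m=a$, $t_1t_2=\hbar$, $\bar u_j=u_jt_1^{c_j}$ and $\mathcal V=\sum_{i\bmod m}t_1^iV_i$. A box $(k,l)$ of $\lambda^j$, counted from $(0,0)$, has weight $\bar u_jt_1^kt_2^l$ in $\mathcal V$. Then $T^{1/2}$ is the $\mathbb Z/m$-invariant part of $\mathcal V\sum_{j=1}^r\bar u_j^{-1}+(t_1^{-1}-1)\mathcal V\mathcal V^*$. The weights of $T^*_M$ are the invariant ones among
$$w=\frac{\bar u_j}{\bar u_{j'}}\,t_1^{\mathrm{arm}_{\lambda^j}(\square)+1}\,t_2^{-\mathrm{leg}_{\lambda^{j'}}(\square)}\quad\text{and}\quad\hbar/w\qquad(\square\in\lambda^j,\ 1\le j,j'\le r). \tag{3}$$

### 2.4 Vertex functions

Let $d$ range over tuples of reverse plane partitions on the $\lambda^j$. Let $\mu(i,j)$ be the partition read along the diagonal $(i,j)$ from the rim inward. A subscript $d$ means that the $k$th term of (2) is multiplied by $q^{\mu_k(i,j)}$. Put $\tilde z_i=t^{v_i-v_{i+1}}z_i$ and
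$$\mathsf V_M=\sum_d\prod_{i,j}\tilde z_i^{|\mu(i,j)|}\;\Phi(T^{1/2}_d-T^{1/2}_0),\qquad F_M=\Gamma(\mathcal N_M)\,\mathsf V_M. \tag{4}$$
The series $\mathsf V_M$ is the quasimap vertex function of [O], computed by localization, after the usual monomial rescaling of the Kähler variables. Lemma 1 shows that $\mathcal N_M-N_M$ is constant on the block.

In (4), monomials equal to $1$ have degree $\ge0$ and monomials equal to $\hbar^{-1}$ have degree $\le0$. Thus every factor (1) is finite and nonzero. Each term is a product of $O(|d|)$ factors $((1-\hbar x)/(1-qx))^{\pm1}$, and all but boundedly many of these lie in a fixed annulus. So $F_M$ converges for $z$ in a fixed polydisc and is meromorphic in $y$.

Expanding each coefficient at $y=0$ also gives a formal series in $y,z$. This double series is usually divergent.

### 2.5 Stable envelopes

The *cell* of $M$ is the Białynicki-Birula cell whose cotangent space at $M$ is $N_M$. Let $E_M$ be the corresponding elliptic stable envelope [AO], written as a single-valued function by means of $\theta$. We normalize it by two conditions:

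- $E_M|_M=\theta(T^*_M-N_M)$;
- $E_M/\theta((T^{1/2})^*)$ is multiplied by $\tilde z_i$ when a Chern root of $V_i$ is multiplied by $q$.

Let $E^-_M$ be the envelope for the opposite chamber, the opposite polarization and the inverse Kähler variables, with $E^-_M|_M=\theta(N_M)$. Put
$$S_{MM'}=E_M|_{M'}\big/E_{M'}|_{M'}.$$

Let $\Lambda\cong\mathbb Z^{r+m}$ be the group of $q$-shifts of $(y,z)$. Define $\varepsilon_M$ by
$$\varepsilon_M\Gamma(N_M)=\exp\Big(\sum_{i=0}^{m-1}\frac{\ln\tilde z_i\,\ln\det V_i|_M}{\ln q}\Big)\,\Phi\big(\text{$A$-moving part of }T^{1/2}_M\big).$$
Shifts multiply $\varepsilon_M$ by monomials.

We use the following results of [AO], which hold for every chamber.

**(S1)** The class $E_M$ is regular away from divisors that do not involve $y$. It is supported on the cells reached from the cell of $M$ by repeatedly taking closures. Like any regular class, it has equal restrictions, on $w=1$, at the two ends of an invariant curve of weight $w$.

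**(S2)** The functions $\varepsilon_MS_{MM'}/\varepsilon_{M'}$ are $\Lambda$-invariant.

**(S3)** Duality [AO, Proposition 3.4]: $(S^{-1})_{MM'}=E^-_{M'}|_M/\theta(N_M)$.

**(S4)** Pole subtraction [AO, §6]: the function $\sum_{M'}S_{MM'}\Gamma(N_{M'})\mathsf V_{M'}$ has no poles in $y$ in a region $0<|y_j|<\epsilon$.

### 2.6 The theorem

**Theorem.** *For all $m,r\ge1$ and every block:*

**(A)** $F_M=F^!_M$ *in* $\mathbb Q(q,\hbar)[[y,z]]$ *for every $M$.*

**(B)** *As meromorphic functions for small nonzero $y_j,z_i$,*
$$F^!_M=\sum_{M'}S_{MM'}F_{M'}.$$

**(C)** $S^!=S^{-1}$. *Equivalently,*
$$\frac{E^!_M|_{M'}}{E^!_{M'}|_{M'}}=\frac{E^-_{M'}|_M}{E^-_M|_M}.$$

For $m=r=1$ this is the self-duality of $\mathrm{Hilb}^n(\mathbb C^2)$ under $(t_1,z,\hbar)\mapsto(z,t_1,q/\hbar)$. For $m=1$ it is mirror symmetry for $\mathcal M(n,r)$ in every chamber.

## 3. A local formula

We use Macdonald's functions $P,Q$ [M, Ch. VI], at first with parameters $(q,\hbar)$. Attach to a partition $\mu$ with $N$ parts, zeros allowed, the variables $s_k=q^{\mu_k}\hbar^{N-k}$. Attach $s'_k$ to $\nu$ in the same way. For interlacing partitions, the Pieri coefficients of [M, VI.6] are
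$$Q_{\nu/\mu}(1)=\Phi\Big(\sum_{k\le l}\Big(\frac{s'_k}{s_l}-\frac{s'_k}{s'_l}\Big)+\frac1\hbar\sum_{k<l}\Big(\frac{s_k}{s'_l}-\frac{s_k}{s_l}\Big)\Big), \tag{5}$$
$$P_{\mu/\nu}(1)=\Phi\Big(\sum_{k\le l}\Big(\frac{s_k}{\hbar s'_l}-\frac{s'_k}{s'_l}\Big)+\sum_{k<l}\Big(\frac{s'_k}{s_l}-\frac{s_k}{\hbar s_l}\Big)\Big). \tag{6}$$
Here $\nu$ has $N$ parts in (5) and $N-1$ parts in (6).

Put
$$Y_{ij}=u_j\sum_{k=1}^{h_{ij}}\hbar^{h_{ij}-k}q^{\mu_k(i,j)},\qquad \alpha_{ij}=Y_{i-1,j}-Y_{ij},\qquad \beta_{ij}=u_j+\hbar Y_{ij}-Y_{i-1,j}.$$
The ratios $\alpha_{ij}/U_{ij}$ and $\beta_{ij}/U_{ij}$ depend only on $M(i,j)$ and the two adjacent partitions. When those are empty, $\hbar\alpha_{ij}=M(i,j)U_{ij}$ and $\beta_{ij}=(1-M(i,j))U_{ij}$.

The next lemma extends formulas of [DS] and [W, Proposition 2.1].

**Lemma 1.** *The character $\mathcal N_M-N_M$ depends only on the charges, and*
$$F_M=\sum_d\ \prod_{M(i,j)=0}Q_{\mu(i,j)/\mu(i-1,j)}(Z_{ij}^{-1})\prod_{M(i,j)=1}P_{\mu(i-1,j)/\mu(i,j)}(Z_{ij})\ \Gamma\Big(\hbar\sum_{i,\;j<j'}\alpha_{ij'}\beta_{ij}^*\Big). \tag{7}$$

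*Proof.* Write $[\,\cdot\,]$ for an indicator. We have
$$\alpha_{ij}=V_{i-1,j}-V_{ij}+[i\le c_j]u_j\hbar^{c_j-i},\qquad \beta_{ij}=\hbar V_{ij}-V_{i-1,j}+[i>c_j]u_j.$$
Multiply out and sum by parts in $i$. The argument of $\Gamma$ in (7) becomes the small part of $T^*_d$, plus
$$\sum_{j<j'}\ \sum_{c_j<i\le c_{j'}}\hbar^{1+c_{j'}-i}u_{j'}/u_j.$$
Taking $d=0$ proves the first claim. It also follows that $\Gamma(\mathcal N_M)$, the small monomials of $T^{1/2}$ and the flips of its large monomials together give the last factor of (7).

Undoing these flips gives a factor $t^{-\delta}$, where $\delta$ is the total degree of the large monomials. Since $\ell_{i-1,j}-\ell_{ij}=M(i,j)-[i\le c_j]$, the coefficient of $|\mu(i,j)|$ in $\delta$ is
$$\begin{aligned}&\sum_{j'>j}(\ell_{i-1,j'}-\ell_{ij'}+[c_{j'}=i])+\sum_{j'<j}(\ell_{ij'}-\ell_{i+1,j'})\\&\qquad=v_i-v_{i+1}+k_{ij}-k_{i+1,j}-M(i+1,j)+[i<c_j].\end{aligned}$$

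The remaining monomials are trivial on $A$, and each involves one column $j$. Up to a term independent of $d$, their sum is
$$\sum_i(Y_{ij}Y_{i-1,j}^*-Y_{ij}Y_{ij}^*)-\sum_{i<c_j}(G_i-\hbar^{-1}G_i^*),\qquad G_i=\hbar^{i-c_j}V_{ij}/u_j.$$
In the first sum, flip the monomials whose numerator index $k$ and denominator index $l$ satisfy $k>l$. When $M(i,j)=1$, also flip those of $Y_{ij}Y^*_{i-1,j}$ with $k=l$. This produces the product of the coefficients (5) and (6). The flipped monomials have total degree $\sum_iM(i,j)|\mu(i,j)|$.

So the column contributes its Pieri coefficients times $t$ to the power $\sum_i([i<c_j]-M(i,j))|\mu(i,j)|$. Collecting all powers of $t$, the weight of $|\mu(i,j)|$ is $Z_{i+1,j}/Z_{ij}$. ∎

The skew Cauchy identity now gives
$$F_M|_{y=0}=\Gamma^!(\mathcal N^!_M). \tag{8}$$

**Lemma 2.** *(a) If $S_{MM'}\ne0$, then $M\preceq M'$.*

*(b) The shifts $z_i\to qz_i$ and $y_j\to qy_j$ multiply $\varepsilon_{M'}/\varepsilon_M$ by, respectively,*
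$$\prod_{j\in\mathbb Z}y_j^{\eta_{ij}}\hbar^{((h'_{ij})^2-h_{ij}^2)/2}\qquad\text{and}\qquad\prod_{i\in\mathbb Z}z_i^{\eta_{ij}}t^{((k'_{ij})^2-k_{ij}^2)/2}.$$
*In particular, $\varepsilon^!_{M'}/\varepsilon^!_M$ has the same multipliers.*

*Proof.* (a) Take a generic cocharacter in the chamber. By (S1), a chain of its orbit closures leads from $M$ to $M'$. Each $V_i$ is globally generated, so it splits on these curves into line bundles of nonnegative degree. Its weights therefore move weakly towards larger column indices. This says that $\eta\ge0$.

(b) The first multiplier is $\det V_i|_{M'}/\det V_i|_M$, which is read from (2).

For the second, fix $j$ and put $x_i=\sum_{j'>j}\ell_{ij'}$ and $k^0_i=\#\{j'>j:c_{j'}\ge i\}$. Then $x_{i-1}-x_i=k_{ij}-k^0_i$. A large monomial $w$ of $T^{1/2}$ contributes $\theta(1/w)/\theta(\hbar w)$ to $\varepsilon_M$, and this is multiplied by $t$ under $w\to w/q$. Up to factors independent of $M$, the multiplier is therefore
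$$\prod_i\tilde z_i^{x_i}\,t^{(v_i-x_i)(x_{i-1}-x_i+k^0_i-k^0_{i+1})}.$$
Only finitely many factors depend on $M$. Summation by parts gives the formula. ∎

Fix $i_0,j_0$. For $L\gg0$, let $M^+$ be $M$ with an extra $1$ at $(i_0+mL,j_0)$ and its periodic images. We call this *adding a distant 1*. It adds a long first row to $\lambda^{j_0}$, and it commutes with transposition.

Let $(u',\zeta')$ be obtained by multiplying $u_j$ by $\hbar$ for $j\equiv j_0 \pmod r$, and $\zeta_i$ by $t$ for $i\equiv i_0\pmod m$. Only ratios of these variables matter.

**Lemma 3.** *As $L\to\infty$, we have $F_{M^+}(u,\zeta)\to F_M(u',\zeta')\,F_\bullet(u,\zeta)$ in the $(y,z)$-adic topology. The series $F_\bullet$ has constant term $1$ and is independent of $M$.*

*Proof.* Modulo terms of degree greater than $D$, formula (7) involves only $|d|\le D$ and $j'-j\le D$. Along a run of zeros in a column the partitions can only grow. Hence, in the long run before the new $1$, they are empty except within distance $D$ of it. Where they are empty, $\alpha$ vanishes.

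For large $L$ the sum therefore splits into two independent factors. The factor near the new $1$ does not involve $M$. In the other factor, the new $1$ only increases $h_{ij}$ by one for $j\equiv j_0$, and $k_{ij}$ by one for $i\equiv i_0$. ∎

## 4. One fixed point

Call a table *standard* if $c_1=\dots=c_r=0$ and all $v_i$ are equal. Then $\mathcal N_M=N_M$. Let $M_n$ be the standard table with partitions $(\varnothing,\dots,\varnothing,(mn))$. Its transpose is the standard table $(\varnothing,\dots,\varnothing,(rn))$.

**Proposition 4.** $F_{M_n}=F^!_{M_n}$ *as formal series.*

*Proof.* Put $\rho=a^!/t$, $b_j=\hbar/u_j$ for $1\le j<r$, and $b'_i=1/\zeta_i$ for $1\le i<m$. We treat $a,t,\rho,b,b'$ as independent variables.

**A trace.** Use Macdonald polynomials with parameters $(q,t)$ in $x=(x_1,\dots,x_n)$. Put
$$\Pi(x,x')=\Gamma\Big(\sum_{i,j}x_ix'_j\Big),\qquad \Delta=\prod_{i\ne j}\frac{\varphi(x_i/x_j)}{\varphi(tx_i/x_j)},\qquad \kappa=\frac{\varphi(t)^n}{\varphi(q)^n},\qquad \mathsf S_\mu=\sum_iq^{\mu_i}t^{n-i}.$$
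Let $\langle\cdot\rangle$ be $1/n!$ times the constant term on $|x_i|=2$. By [M, VI.9],
$$\langle\Delta\,P_\mu(x)Q_\nu(x^{-1})\rangle=\delta_{\mu\nu}\,\kappa\,\Phi^!(\mathsf S_\mu). \tag{9}$$

With $\mathsf X_e=\sum q^{e_i}x_i$, define
$$\mathcal O(b')f(x)=\sum_{e\in\mathbb N^n}(t^nb')^{|e|}\,\Phi(\mathsf X_e\mathsf X_0^*-\mathsf X_e\mathsf X_e^*)\,f(q^ex).$$
Its coefficients are rational in $x$ and polynomial in $t$. We claim that
$$\mathcal O(b')P_\mu=\Phi^!(b'\mathsf S_\mu)P_\mu. \tag{10}$$

Let $D(x)$ be the Vandermonde product. The operators
$$\sum_{|e|=l}\frac{D(q^ex)}{D(x)}\,\Phi(\mathsf X_e\mathsf X_0^*-\mathsf X_0\mathsf X_0^*)\,T_{q,x}^e\qquad(l\ge0)$$
commute with one another [NS]. Conjugating them by $D(x)\Phi(\mathsf X_0\mathsf X_0^*)$ gives the coefficients of $\mathcal O$, up to scalars. The coefficient with $l=1$ is a multiple of Macdonald's operator for $(q,t)$.

For generic $t$, an eigenfunction of that operator of the form $x^\mu\cdot(\text{series in }x_{i+1}/x_i)$ is determined by its leading coefficient. In the limit $x_1\gg\dots\gg x_n$, the coefficient of the shift $e$ in $\mathcal O$ tends to $\prod_i(t^{n-i+1}b')^{e_i}(\hbar)_{e_i}/(q)_{e_i}$. The $q$-binomial theorem gives (10).

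For an integer $k\gg0$ put
$$I_k=\frac{a^{-k\binom n2}}{\kappa}\Big\langle\Delta\,(x_1\cdots x_n)^k\,\Pi(x^{-1},1)\,\Pi(x,b)\,\big[\mathcal O(b'_1)\cdots\mathcal O(b'_{m-1})\Pi(ax',x^{-1})\big]_{x'=x}\Big\rangle,$$
where the operators act on $x'$. We evaluate $I_k$ in two ways.

**First evaluation.** Expand $\Pi(ax',x^{-1})=\sum a^{|\mu|}P_\mu(x')Q_\mu(x^{-1})$. Apply (9), (10), and the Pieri rule (5) with $t$ in place of $\hbar$.

Each factor $\Pi(x,b_j)$ adds a horizontal strip. The factor $\Pi(x^{-1},1)$ removes one. Inverting $x$ shows that its coefficient is (5) with $s,s'$ interchanged in the two mixed ratios. So $I_k$ is a sum over interlacing chains
$$\mu=\nu^0\prec\nu^1\prec\dots\prec\nu^{r-1},\qquad \nu^0\prec\nu^{r-1}+k^n.$$

Write $\nu^j_i=k(n-i)+d^j_i$. The chain carries the monomial $a^{|d^0|}\prod b_j^{|d^j|-|d^{j-1}|}$. For a fixed monomial and large $k$, the interlacing conditions reduce to
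$$0\le d^0_n\le\dots\le d^{r-1}_n\le d^0_{n-1}\le\dots\le d^{r-1}_1.$$
These are the reverse plane partitions on the row $(rn)$.

At $\rho=q^k$, the characters $\mathsf S_j=\mathsf S_{\nu^j}=\sum_i(a^!)^{n-i}q^{d^j_i}$ are the tautological characters of $X^!$. The weight of the chain is $\Phi^!(T')$, where $T'$ is obtained from the polarization of $X^!$,
$$\mathsf S_0\Big(1+\sum b'_i\Big)+\sum_{j=1}^{r-1}\mathsf S_j\mathsf S_{j-1}^*+\frac{\mathsf S_0\mathsf S_{r-1}^*}{a^!}-\sum_{j=0}^{r-1}\mathsf S_j\mathsf S_j^*,$$
by flipping the monomials that contain a negative power of $a^!$.

At $d=0$ this weight is $\Gamma^!(\mathcal N^!_{M_n})$. The flipped monomials have total degree $|d^0|-|d^{r-1}|$, and
$$\hbar^{|d^0|-|d^{r-1}|}\,a^{|d^0|}\prod b_j^{|d^j|-|d^{j-1}|}=\prod y_j^{|d^j|}.$$
Each weight $\Phi^!(T')$ is holomorphic at $t=\rho=b'=0$. Therefore each Taylor coefficient of $I_k$ in $a,t,b,b'$ equals, for large $k$, the corresponding coefficient of $F^!_{M_n}$ at $\rho=q^k$.

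**A summation formula.** Put
$$J(x)=\frac{\prod_{i\ne j}\varphi(x_i/x_j)}{\prod_{i,j}\varphi(ax_i/x_j)\prod_i\varphi(1/x_i)},\qquad x_\nu=(q^{\nu_i}a^{n-i})_i,\qquad R_0=\prod_{i=1}^n\frac1{\varphi(q)\varphi(a^i)}.$$
We claim that for every symmetric polynomial $f$,
$$\langle Jf\rangle=\sum_{\ell(\nu)\le n}R_\nu f(x_\nu),\qquad \frac{R_\nu}{R_0}=\frac{J(q^\nu x)}{J(x)}\Big|_{x=x_\varnothing}. \tag{11}$$

To prove this, use Macdonald polynomials with parameters $(q,a)$. The Cauchy identity, (9) and the specialization formula [M, VI (6.17)] give
$$\langle JP_\lambda\rangle=R_0\,P_\lambda(x_\varnothing)\prod_i\varphi(qx_{\lambda,i})=R_0\sum_\nu\frac{(-q)^{|\nu|}q^{n(\nu')}}{c'_\nu}P_\lambda(x_\varnothing)P_\nu(x_\lambda).$$
By the evaluation symmetry [M, VI (6.6)], we have $P_\lambda(x_\varnothing)P_\nu(x_\lambda)=P_\nu(x_\varnothing)P_\lambda(x_\nu)$. The stated value of $R_\nu$ then follows from the product formulas
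$$P_\nu(x_\varnothing)=a^{n(\nu)}\prod_{i<j}\frac{(a^{j-i+1})_{\nu_i-\nu_j}}{(a^{j-i})_{\nu_i-\nu_j}},\qquad c'_\nu=\prod_i(qa^{n-i})_{\nu_i}\prod_{i<j}\frac{(qa^{j-i-1})_{\nu_i-\nu_j}}{(qa^{j-i})_{\nu_i-\nu_j}}.$$
They also show that $R_\nu$ is holomorphic and bounded by $C^{|\nu|+1}$ on $|a|\le1/2$.

**Second evaluation.** Write the integrand of $I_k$ as $(x_1\cdots x_n)^kJf$. Each coefficient of $f$ in $t,b,b'$ is rational in $x$, with possible poles on the torus only at $x_i/x_j\in q^{\mathbb Z}$.

These poles cancel. Indeed, $\mathcal O$ preserves symmetric polynomials by (10), and the presence of a pole depends only on finitely many jets of the symmetric function on which $\mathcal O$ acts. So each coefficient is a Laurent polynomial in $x$, and (11) applies to it for large $k$.

We obtain a sum over $d^0=\nu$ and the successive shifts $d^i-d^{i-1}\in\mathbb N^n$ made by the operators. The factor $\prod(ax_i/x_j)_{d^{m-1}_i-d^0_i}$ vanishes at $x_\nu$ unless $d^{m-1}_{i+1}\le d^0_i$ for all $i<n$. Thus $d$ is a reverse plane partition on $(mn)$.

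The term $d=0$ is $\Gamma(N_{M_n})$, where $N_{M_n}=(a+\sum b_j)(1+a+\dots+a^{n-1})$. The term $d$ is this constant times
$$q^{k|d^0|}\prod_i(t^nb'_i)^{|d^i|-|d^{i-1}|}\ \Phi(T''_d-T''_0).$$
Here $T''$ is $T^{1/2}$ with the summands $a^{-1}V_0V_{m-1}^*$, $-V_0V_0^*$ and $V_0/u_r$ flipped. These have total degree $n(|d^0|-|d^{m-1}|)+|d^0|$. Undoing the flips turns the monomial into $\prod z_i^{|d^i|}$ at $\rho=q^k$.

Hence each coefficient of $I_k$ also equals, for large $k$, the corresponding coefficient of $F_{M_n}$ at $\rho=q^k$. Here $F_{M_n}$ is expanded first in $t,b,b'$ and then in $a$.

**Conclusion.** The coefficients on both sides are holomorphic near $\rho=0$ and agree at $\rho=q^k$ for all large $k$. So they agree identically.

It remains to compare the orders of expansion. A coefficient of $F_{M_n}$ in $\rho,b,b'$ is $\Gamma(a+\dots+a^n)$ times a rational function of $(a,t)$. We have just shown that its iterated expansion lies in $\mathbb C[[a,t]]$. A rational function with this property is regular at the origin, so the order of expansion does not matter. The coefficients in $a,\rho,b,b'$ are rational in $t$ on both sides, and are therefore equal. ∎

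## 5. Rationality of the difference equations

Let $K=\mathbb C(y,z)$. Let $\sigma$ be a cocharacter of $A$, and let $\tau$ be a Laurent polynomial symmetric in the Chern roots of each $V_i$. Define
$$\mathsf V_M^{\sigma,\tau}=\sum_d\tilde z^{\,d+\langle\sigma,\det V|_M\rangle}\ \tau_{d,\sigma}\ \Phi(T^{1/2}_{d,\sigma}-T^{1/2}_0),$$
where the subscript $\sigma$ means the substitution $y\to q^\sigma y$. Every shift of $\varepsilon_MF_M$ has the form $\varepsilon_M\Gamma(\mathcal N_M)\mathsf V_M^{\sigma,\tau}$, up to a factor in $K$ independent of $M$.

**Proposition 5.** *There is an invertible matrix $\Psi$ over $\mathbb C(y)[[z]]$ such that, for all $\sigma$ and $\tau$, the row vector $(\mathsf V_M^{\sigma,\tau})_M\Psi$ has entries in $K$.*

For related results see [O, §8] and [Z]. We give a proof because we need every $\sigma$, including those that shift $a$. The method is the Borel–Dwork criterion, applied over a field of rational functions in $q$.

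*Proof.* We may assume that $\tau$ has integer coefficients, and treat $q$ and $\hbar$ as variables.

**A pairing.** Consider $\sigma$-twisted quasimaps from $\mathbb P^1$ to $X$, with $\mathbb C^*_q$ rotating $\mathbb P^1$ [O, §§4.3, 8.2]. The fixed points are triples $(M,d,d')$. The polarization has fibre $T^{1/2}_{d,\sigma}$ at $0$ and $T^{1/2}_{-d'}$ at $\infty$. Put
$$H=\frac{T^{1/2}_{d,\sigma}-T^{1/2}_0}{q-1},\qquad H'=\frac{T^{1/2}_{-d'}-T^{1/2}_0}{q^{-1}-1}.$$
The virtual tangent space is
$$T_MX+(qH-\hbar^{-1}H^*)+(q^{-1}H'-\hbar^{-1}(H')^*).$$

Twist the virtual structure sheaf by $(-1)^{\mathrm{rk}}\det^{-1}$ of $R\Gamma(T^{1/2}(-\infty))$, whose character is $qH+H'$. Insert $\tau$ at $0$ and $\tau'$ at $\infty$. By localization, the generating series of Euler characteristics is
$$f=\sum_M\mathsf V_M^{\sigma,\tau}\,\Psi_{M\tau'}.$$
Here $\Psi_{M\tau'}$ is $\mathsf V_M^{0,\tau'}\big/\prod_{w\in T^*_M}(1-w)$, with $q$ inverted and $\tilde z$ rescaled by powers of $q$. Tautological classes separate the fixed points. So we can choose a list of $\tau'$ making $\Psi$ invertible at $z=0$. It remains to show that $f$ is rational.

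Put $z_i=x\xi_i$ and $\mathbf k=\mathbb Q(y,\hbar,\xi)$. By homogeneity, it suffices to prove rationality in $x$ over $\mathbf k(q)$.

**Integrality.** The quasimap spaces are proper over the scheme of sections of the twisted affinization of $X$ ([CKM], [O, §4.3]). That scheme embeds equivariantly in a vector space which is independent of the degree and is contracted by a cocharacter of $T$. Hence all coefficients of $f$ have a common denominator.

After clearing it, and multiplying by a power of $x$, we have $f=\sum_{N\ge0}f_Nx^N$ with $f_N\in\mathbf k[q^{\pm1}]$. Each ratio $(1-\hbar w)/(1-qw)$ has bounded order at $q=0$ and at $q=\infty$. So the exponents of $q$ in $f_N$ are at most $C(N+1)$ in absolute value.

**Meromorphy.** We claim that for each $R$ there is $Q\in\mathbf k(q)[x]$, with $Q(0)=1$, such that the $N$th coefficient of $Qf$ has $q$-adic order at least $RN-O(1)$. It suffices to show this for $\mathsf V^{\sigma,\tau}_M$ and for $\Psi_{M\tau'}$, one monomial of the insertion at a time.

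Partition the cone of reverse plane partitions into finitely many sets $d^0+\sum_i\mathbb Ng_i$, with linearly independent $g_i$. Choose them so that each degree in (1) is an affine function of the coordinates $e_i$ whose linear coefficients have one sign. After flips, the summand is
$$\prod_i(C_ix^{n_i})^{e_i}\ G(q^{e_1},q^{e_2},\dots),\qquad n_i>0,$$
where $G(\omega)$ is a constant times a finite product of factors $\varphi(B\omega^\beta)^{\pm1}$ with $\beta\ge0$, $\beta\neq0$. This also covers $\Psi$, because inverting $q$ in (1) gives a ratio of the same kind times an exponential in $\delta$.

Remove finitely many lower-dimensional layers, which are handled by induction. We may then assume $\mathrm{ord}_qB\ge|\beta|$. Thus $G=\sum G_\alpha\omega^\alpha$ with $\mathrm{ord}_qG_\alpha\to\infty$, and the sum equals
$$\sum_\alpha G_\alpha\prod_i(1-C_iq^{\alpha_i}x^{n_i})^{-1}.$$
On any $q$-adic disc, only finitely many distinct factors $1-C_iq^{\alpha_i}x^{n_i}$ have zeros. Multiplying by them gives a series that converges on the disc. This proves the claim.

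**Hankel determinants.** The Laurent polynomial $\det(f_{i+j})_{0\le i,j\le N}$ has degree at most $C(N+1)^2$ in $q$. Column operations using $Q$ replace all but $\deg Q$ columns by coefficients of $Qf$. So its order at $q=0$ is at least $RN^2-O(N)$. Taking $R>C$, it vanishes for all large $N$. By Kronecker's criterion, $f$ is rational. ∎

**Corollary 6.** *Both $F_M$ and $F^!_M$ lie in $\Gamma^!(\mathcal N^!_M)\cdot\mathbb C(z)[[y]]$.*

*Proof.* For $F^!_M$ this holds by definition.

By (7), each $y$-coefficient of $F_M$ is a finite sum of products, over the columns, of vertex functions with insertions. Each factor belongs to a variety with one fixed point: take the single partition $\lambda^j$ on a very long cycle.

By Proposition 5, the ratio of such a vertex function to the one without insertion is rational. It is also a power series, so it stays rational when its Kähler variables are specialized to monomials in $z$. Now use (8). ∎

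## 6. Proof of (A)

### 6.1 Rigid tables

Call $M$ *rigid* if no other table in its block has both the same $A$-weights of all $\det V_i$ and the same multiset of hook lengths of $\lambda^1,\dots,\lambda^r$ taken together.

**Lemma 7.** *Let $L_j$ be the length of the first row of $\lambda^j$, and let $b$ be the total number of other boxes. If $b\ll L_1\ll\dots\ll L_r$, then $M$ is rigid.*

*Proof.* Let $(\pi^j)$ be a tuple of partitions with the same data. The weights of the $\det V_i$ determine each $|\lambda^j|$ and the total sum of contents. Put $L=L_r$. In both tuples, hooks longer than $L/2$ occur only in the last partition.

The partition $\pi^r$ has the same size and the same longest hook as $\lambda^r$. So at most $b$ of its boxes lie outside its principal hook. It also has a non-principal hook of length $L-b-1$. Hence, after possibly transposing it, at most $3b$ of its boxes lie outside its first row.

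The first-row hook lengths of both partitions are then $1,\dots,\lfloor L/2\rfloor$ together with all hook lengths greater than $L/2$. First-row hook lengths determine a partition. So $\pi^r$ is $\lambda^r$ or its transpose.

Remove these hooks and repeat for $r-1,\dots,1$. Transposing $\lambda^j$ negates its sum of contents, which is about $L_j^2/2$. Since these numbers increase rapidly, no transposition can occur. ∎

Let $\mathbb F$ be the fraction field of $\mathbb C[[y,z]]$. For a table $P$ and $f\in\mathbb F$, put $m_P(\gamma)=\gamma\varepsilon_P/\varepsilon_P$ and
$$[f]_P=\big(m_P(\gamma)\,\gamma f\big)_{\gamma\in\Lambda}\in\mathbb F^\Lambda.$$

**Lemma 8.** *Let $M$ be rigid, let $B$ be a subset of its block, and let $F'$ denote either $F$ or $F^!$. If $[F_M]_M$ lies in the $\mathbb F$-span of the $[F'_P]_P$ for $P\in B$, then $M\in B$ and $F_M=F'_M$.*

*Proof.* Write $[F_M]_M=\sum C_P[F'_P]_P$ with minimal support. Applying a shift and using minimality gives $\gamma C_P=C_P\,m_P(\gamma)/m_M(\gamma)$.

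Embed $\mathbb F$ in a field of iterated Laurent series. Shifts preserve leading monomials. So whenever $C_P\ne0$, the ratio $m_P(\gamma)/m_M(\gamma)$ is constant. This has two consequences. First, $P$ and $M$ have the same $A$-weights of $\det V_i$. Second, $C_P$ is an eigenvector of all shifts, hence a constant times a monomial.

Now apply Corollary 6 to $F_M=\sum C_PF'_P$. Shifts multiply each $\Gamma^!(\mathcal N^!_P)$ by a rational function. By the same minimal-support argument, series of this kind whose pairwise ratios are irrational are linearly independent over $\mathbb C(z)$.

We check that $\Gamma^!(E)$ is irrational when $E=\mathcal N^!_P-\mathcal N^!_{P'}\ne0$. We may take $q,t>0$. We have $\Gamma^!(E)=\prod\varphi(w)^{-n_w}$ with $\sum n_ww=(1-q/t)E$, and this sum stays nonzero when monomials are grouped modulo $q^{\mathbb Z}$. Choose a surviving class $w$ of maximal degree in $z$. For each large $j$, some component of $wq^j=1$ is shared with no other surviving class. So there are infinitely many zero or polar divisors.

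We may therefore discard all $P$ with $\mathcal N^!_P\ne\mathcal N^!_M$. The $z$-degrees of the monomials of $\mathcal N^!_P$ are the hook lengths. By rigidity only $P=M$ remains, and comparing constant terms gives $C_M=1$. ∎

### 6.2 Moving along invariant curves

In this subsection the block is standard. A *difference operator* is a finite $K$-linear combination of shifts.

**Lemma 9.** *Let $M,M'$ be the ends of an invariant curve of weight $w$. Suppose the weight of this curve is the only weight of $T^*_{M'}$, counted with multiplicity, that is a power of $w$. Then every difference operator that kills $\varepsilon_MF_M$ kills $\varepsilon_{M'}F_{M'}$.*

*Proof.* The vector $\mathbf F=(\varepsilon_PF_P)_P$ does not depend on the chamber. Passing to the opposite chamber if necessary, assume that the curve's weight at $M'$ is not in $N_{M'}$.

By (S2)–(S4), we have $\mathbf F=\mathbf A\mathbf G$. Here $\mathbf G$ has no poles in $y$ deep in the chamber, and $\mathbf A$ is the $\Lambda$-invariant matrix
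$$\mathbf A_{PP'}=\frac{\varepsilon_P\,E^-_{P'}|_P}{\varepsilon_{P'}\,\theta(N_P)}.$$

Choose a component $D$ of $w=1$ on which the only characters of $T$ lying identically in $q^{\mathbb Z}$ are the powers of $w$. Then $\theta(N_{M'})$ does not vanish on $D$. By (S1), row $M'$ of $\mathbf A$, minus a suitable scalar multiple of row $M$, vanishes on $D$. By invariance, the same holds on every translate of $D$.

Let $\mathcal D$ be the operator, with denominators cleared. Then $\mathcal D\mathbf F=\mathbf A(\mathcal D\mathbf G)$. If its $M$-component is zero, its $M'$-component vanishes on infinitely many translates of $D$. That component is $\varepsilon_{M'}\Gamma(N_{M'})$ times a series in $z$ whose coefficients are rational in $y$. So it is zero. ∎

**Lemma 10.** *Let $M$ lie in the block of $M_n$. Suppose the length $L$ of the first row of $\lambda^r$ is large in terms of the number of other boxes. Then every difference operator that kills $\varepsilon_{M_n}F_{M_n}$ kills $\varepsilon_MF_M$.*

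*Proof.* Call that row the *reservoir*, and colour boxes by their content modulo $m$. A *move* transfers some boxes between the end of the reservoir and the end of one other row, preserving their colours and keeping all the $\lambda^j$ partitions. Throughout, the number of boxes outside the reservoir will be bounded independently of $L$.

**Each move satisfies the hypotheses of Lemma 9.** Suppose $h$ boxes are moved. The two fixed points correspond to monomial submodules of $\mathbb C[x_1,x_2]^r$. These are the kernels of two colour-preserving surjections $f,f'$ from one larger monomial submodule onto $\mathbb C[x_1]/(x_1^h)$. The kernels of the maps $\alpha f+\beta f'$ form an invariant $\mathbb P^1$. Its weight $w$ has $t_1$-degree $\pm L+O(1)$.

By (3), the weights of $t_1$-degree $\pm L+O(1)$ come from boxes of the reservoir, and they are pairwise distinct. No two are inverse to each other. That would require the leg to decrease by one when the arm increases by one, which is impossible along a row. Higher powers of $w$ have too large a degree to occur.

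**Moves connect $M$ to $M_n$.** Call the nonempty rows of $M$ other than the reservoir *active*. The *end colour* of a row is the colour of its last box, or of the position just before the row if it is empty. A move exchanges the end colours of the two rows involved. The multiset of end colours of the active rows and the reservoir is determined by $v$. So it is the same for $M$ and $M_n$.

Starting from either table, lengthen the active rows from top to bottom until all gaps between them are large. Short moves now realize any permutation of the end colours, so we can make the end colours of the two tables agree.

Two successive moves on one row restore the end colours and lengthen that row by any large multiple of $m$. Working from top to bottom again, we bring both tables to the same one. ∎

### 6.3 End of the proof

**Standard tables with long rows.** Let $M$ be standard and satisfy the hypotheses of Lemmas 7 and 10. For $\gamma\in\Lambda$ consider the vector $\mathbf v_\gamma=(m_P(\gamma)\,\gamma F^!_P)_P$. By Lemma 2(b) and Proposition 5 for $X^!$, the $\mathbb F$-linear relations among the $\mathbf v_\gamma$ are spanned by $K$-linear ones.

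A $K$-linear relation is a difference operator that kills every $\varepsilon_PF^!_P$. By Proposition 4 it kills $\varepsilon_{M_n}F_{M_n}$. By Lemma 10 it kills $\varepsilon_MF_M$. Therefore $[F_M]_M$ lies in the $\mathbb F$-span of the $[F^!_P]_P$, and Lemma 8 gives $F_M=F^!_M$.

**Removing a distant 1.** The tables $M_n$ arise by adding a distant $1$ to a fixed table with no inversions, for which $F=F^!=1$. Proposition 4 and Lemma 3 therefore give $F_\bullet=F^!_\bullet$. By translation this holds for every position $(i_0,j_0)$. Consequently, if (A) holds for $M^+$ for all large $L$, it holds for $M$.

**Arbitrary tables.** Let $M_0$ be the standard table with empty partitions. A table is standard exactly when its difference from $M_0$ has zero sum along every row and column.

Formula (7) is covariant under translations. So we may translate a given $M$ until $M\le M_0$ entrywise, with strict inequality somewhere in each column. For each cell $(i_0,j_0)$ where they differ, modulo the period, add a distant $1$ at $(i_0+mL,j_0)$. Do this successively, at rapidly increasing distances, with the last $r$ additions in columns $1,\dots,r$.

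The result is standard and satisfies the hypotheses of Lemmas 7 and 10. So (A) holds for it. Removing the added entries in reverse order proves (A) for $M$. ∎

## 7. Proof of (B)

Put $G=\sum_{M'}S_{MM'}F_{M'}$. Set $y=x\xi$, where the $\xi_j$ are small and have generic absolute values. Consider the circles $|x|=|q|^k$ for $k\ge0$.

On these circles the factors in (4) are uniformly bounded above and below. So the coefficient $f_d(x)$ of $z^d$ in any $F_{M'}$ satisfies $|f_d|\le C^{|d|+1}$ there. Moreover, $f_d$ is holomorphic inside the $k$th circle once $k\ge C(|d|+1)$. By (S2) and Lemma 2, on the $k$th circle we have
$$S_{MM'}=O\big((C\max|z_i|)^k\big)\qquad(M'\ne M).$$

For small generic $z$, (S4) shows that $G$ is holomorphic on a punctured disc in $x$. It is bounded on the circles, so it is holomorphic at $x=0$.

Compute its coefficient of $x^h$ by Cauchy's formula on the $k$th circle, and let $k\to\infty$. If $z$ is small enough in terms of $h$, the terms with $M'\ne M$ tend to zero.

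In the term $M'=M$, the integral of $f_d$ equals the Taylor coefficient $[x^h]f_d$ for $k\ge C(|d|+1)$. For every $k$ it is therefore bounded by $C_h^{|d|+1}$, for a constant $C_h$. Dominated convergence gives
$$[x^h]G=\sum_dz^d\,[x^h]f_d$$
for small enough $z$.

By (A), the right side is the Taylor series of $[x^h]F^!_M$, which is holomorphic near $z=0$. Both $[x^h]G$ and $[x^h]F^!_M$ are meromorphic on a connected region $0<|z_i|<\epsilon$ independent of $h$. So they agree on that region. Hence $G=F^!_M$. ∎

## 8. Proof of (C)

Applying (B) to $X$ and to $X^!$ gives $(S^!S-1)F=0$. We have not shown that all the $F_M$ are linearly independent, so one more step is needed.

**Lemma 11.** *If $M$ is rigid, column $M$ of $S^!S-1$ is zero.*

*Proof.* By (S2) and Lemma 2(b), the matrix $\varepsilon(S^!S-1)\varepsilon^{-1}$ is $\Lambda$-invariant. So it kills every shift of the vector $(\varepsilon_PF_P)_P$.

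A nonzero entry in column $M$ would put $[F_M]_M$ in the span of the other $[F_P]_P$ over meromorphic functions. This is a condition on minors, and a minor vanishes exactly when its formal expansion does. So the same would hold over $\mathbb F$, contradicting Lemma 8. ∎

Now add the same distant $1$ to every table of a block. The resulting tables form a subset $I$ of one block, with variety $X^+$.

The subset $I$ is convex for $\preceq$. Indeed, if $M^+\preceq P\preceq (M')^+$, then the function $\eta$ for $(M^+,P)$ is supported inside the support of the one for $(M,M')$. So $P$ differs from $M^+$ only in a bounded region. By Lemma 2(a), restriction to $I$ therefore commutes with products and inverses of our triangular matrices.

**Lemma 12.** *For a sufficiently distant $1$, we have $S^+|_I(u,\zeta)=S(u',\zeta')$.*

*Proof.* Give $X$ the parameters $(u',\zeta')$, fix generic $z$, and put $\mathbf C=S^+|_I\,S^{-1}$. By Lemma 2(b), corresponding entries of $S^+|_I$ and $S$ have the same multipliers. Thus, under $y\to qy$, each off-diagonal entry of $\mathbf C$ is multiplied by a nonconstant monomial in $z$. A holomorphic function on $A$ with this property is zero, as its Laurent expansion shows. So it suffices to prove that $\mathbf C$ has no poles in $y$.

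**Comparison of characters.** Let $L$ now denote the length of the new row. Let $\bar u$ be the character $\bar u_{j_0}$ of $X$. The corresponding character of $X^+$ is $\bar u/t_2$, and on $I$ we have
$$\mathcal V^+=\mathcal V+\bar ut_2^{-1}(1+t_1+\dots+t_1^{L-1}). \tag{12}$$
Substituting, and taking $\mathbb Z/m$-invariant parts throughout, we get $T^*X^+=T^*X+B+\hbar B^*$, where
$$B=B_0+B_1,\qquad B_0=\sum_{j=1}^r\sum_{h=1}^Lt_1^h\bar u/\bar u_j,\qquad B_1=\bar ut_1^L(t_2^{-1}-1)\mathcal V^*.$$
All monomials of $B_1$ are small. Let $B_\infty$ be the large part of $B+\hbar B^*$. It is $\hbar B_1^*$ plus a character independent of $\mathcal V$.

Up to terms independent of $\mathcal V$, we also have
$$(T^{1/2}X^+)^*-(T^{1/2}X)^*-B_\infty=G-\hbar G^*,\qquad G=\bar u(t_1^Lt_2^{-1}-1)\mathcal V^*.$$
The factor $\theta(G-\hbar G^*)$ changes the multiplier for a Chern root of $V_i$ by $t^{[i\equiv c_{j_0}]-[i\equiv i_0]}$, which equals $\tilde z_i/\tilde z^+_i$. Hence, after the substitution (12), the quotient $E_{M^+}/\theta(B_\infty)$ has the same multipliers in the Chern roots as $E_M$. The same holds for the opposite envelopes, using the small part of $B+\hbar B^*$.

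**The divisors.** Let $D\subset A$ be an irreducible divisor. The characters of $T$ lying identically in $q^{\mathbb Z}$ on $D$ form a cyclic group $\Xi$. Near a generic point of $D$, elliptic classes are equivariant classes on the fixed locus of $\ker\Xi$ [AO, §2].

*Case 1: $\Xi$ contains no tangent weight of $X$ and no nontrivial ratio of Chern roots at fixed points of $X$.*

Then $S$ and $S^{-1}$ are regular along $D$. The points of $I$ lie in distinct components of the fixed locus in $X^+$. By convexity, in the component of $(M')^+$ there is no other table $P$ with $M^+\preceq P\preceq (M')^+$. So near $(M')^+$ the class $E_{M^+}$ on this component is supported on the cell of $(M')^+$ alone. Its restriction is then divisible by the Euler class of the normal bundle of that cell. Thus $S^+|_I$ is regular along $D$.

*Case 2: all other $D$.*

Now $\Xi$ belongs to a finite list independent of $L$. The algebra of functions on $X$ has generators of weights $t_1^kt_2^l$ with $k,l\ge0$, and $t_1^kt_2^l\bar u_j/\bar u_{j'}$ with $k,l\ge1$. These weights, and all monomials of $B_0$ and $\hbar B_0^*$, are positive in the lexicographic order by $t_2$-degree and then $t_1$-degree.

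For large $L$, a monomial of $B_1$ or $\hbar B_1^*$ can lie in $\Xi$ only if it is a positive power of $t_1$. So all the characters just listed that lie in $\Xi$ are positive powers of one generator. Either none of them is large, or none is small.

Suppose none is large. The fixed locus of $\ker\Xi$ in $X$ is proper over a contracted affine variety, so it is covered by its cells. The $E_M$ are triangular, with the Euler classes of these cells on the diagonal. Hence they form a local basis of sections near $D$.

By Kirwan surjectivity [MN], the class $E_{M^+}$ is locally a regular symmetric function of the Chern roots. The factor $\theta(B_\infty)$ is invertible along $D$. So (12) makes $E_{M^+}/\theta(B_\infty)$ a regular local section of the same line bundle on $X$. Its restriction to $M'$ is $S^+_{M^+(M')^+}\,E_{M'}|_{M'}$. Its coordinates in the local basis are therefore the entries of row $M$ of $\mathbf C$, and these are regular.

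If none is small, the same argument with $E^-$ and (S3) shows that $\mathbf C^{-1}$ is regular. Since $\mathbf C$ is unitriangular, it is regular too. ∎

To finish, add distant $1$s successively to columns $1,\dots,r$, at rapidly increasing distances. By Lemma 7, every table of the original block becomes rigid. By Lemma 11, the matrix $S^!S$ of the enlarged block restricts to the identity on these tables.

Adding a distant $1$ commutes with transposition. So Lemma 12, applied on both sides, identifies this restriction with the matrix $S^!S$ of the original block, at rescaled parameters. Hence $S^!S=1$. The second form of (C) follows from (S3). ∎
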